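\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Three conditions determine all $3$-local profiles of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Linial and Morgenstern determined how few $3$-cliques and $3$-anticliques a large graph must have in order to be necessarily $3$-universal. We determine the entire set $\Pi_3$ of possible joint densities of the four $3$-vertex graphs. The main step is a sharp lower bound on the triangle density in terms of the edge density and the variance of the degrees. In particular, we find the least possible density of induced $3$-vertex paths at every level below the Linial--Morgenstern threshold.
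\end{abstract}

\section{Introduction}

We begin with the object of study.

\begin{defn}
For $i=0,1,2,3$ let $p_i(G)$ be the probability that three distinct random vertices of the graph $G$ span exactly $i$ edges. The vector $(p_0,p_1,p_2,p_3)$ is the {\em $3$-local profile} of $G$. The set of all limits of such vectors, along sequences of graphs whose orders tend to infinity, is called $\Pi_3$.
\end{defn}

A sequence of graphs is {\em $3$-universal} if all four densities stay bounded away from zero. Goodman~\cite{goodman} showed that $p_0+p_3\ge\frac14$ on $\Pi_3$, and Linial and Morgenstern~\cite{LM} proved the following.

\begin{thm}[Linial--Morgenstern]\label{thm:LM}
Let $\theta=0.427373\ldots$ be the largest root of $\theta^3+\theta^2-\theta+\frac16$, and let $\rho=6\theta^2(1-2\theta)=0.159181\ldots$. If $p\in\Pi_3$ and $p_0,p_3<\rho$, then all four coordinates of $p$ are positive. The constant $\rho$ is best possible.
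\end{thm}

This theorem locates one point on the boundary of $\Pi_3$. It does not say how large $p_1$ and $p_2$ must be, nor what happens when $p_0$ and $p_3$ obey different bounds. Both questions are special cases of a problem that is raised in \cite{hlnps,LM} and again in \cite{gghhkv}.

\begin{prob}\label{prob}
Describe the three-dimensional set $\Pi_3$.
\end{prob}

Previous work describes two-dimensional projections and sections. Huang, Linial, Naves, Peled and Sudakov~\cite{hlnps} found the projection to the $(p_0,p_3)$ plane and the face $p_3=0$. Glebov, Grzesik, Hu, Hubai, Kr\'al' and Volec~\cite{gghhkv} treated the other coordinate planes. Ahlswede and Katona~\cite{AK} compared edges with $2$-edge paths, and Razborov~\cite{razborov} found the least triangle density for each edge density. For regular graphs the least triangle density is due to Lo~\cite{lo} up to edge density $\frac45$, and follows in general from Chase's proof~\cite{chase} of the Gan--Loh--Sudakov conjecture. Recently Blekherman and Raymond~\cite{BR} found the lower boundary of the profile of $K_2,K_p,K_q$. They remark that they know of no non-trivial three-dimensional profile that has been computed in full.

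Here we solve Problem~\ref{prob}. Some notation is needed. To a probability vector $p=(p_0,p_1,p_2,p_3)$ we attach the numbers
\[
e=\tfrac13(p_1+2p_2+3p_3),\qquad v=\tfrac13p_2+p_3-e^2 .
\]
For $p\in\Pi_3$ these are the limiting edge density and the limiting variance of the normalized degrees. Complementation reverses $p$, replaces $e$ by $1-e$, and preserves $v$. The triple $(e,v,p_3)$ determines $p$, since
\begin{equation}\label{eq:coords}
\begin{gathered}
p_0+p_3=1-3e(1-e)+3v,\\
p_1=3(e-2e^2-2v+p_3),\qquad p_2=3e-1+p_0-2p_3 .
\end{gathered}
\end{equation}

Given $0\le e<1$, let $j\ge0$ be the integer with $\frac1{j+2}<1-e\le\frac1{j+1}$, and put
\[
T(c)=3jce-3j(j+1)c^2+j(j+1)(j+2)c^3 .
\]
Let $c_R\in(\frac1{j+2},\frac1{j+1}]$ solve $(j+1)c^2+(1-(j+1)c)^2=1-e$. The complete multipartite graph with $j+1$ parts of relative size $c_R$ and one smaller part has edge density $e$ and triangle density $T(c_R)$. We use the following theorem of Razborov~\cite{razborov}, stated for graphons (see~\cite{lovasz}).

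\begin{thm}[Razborov]\label{thm:raz}
Every graphon of edge density $e$ has triangle density at least $T(c_R)$.
\end{thm}

For $v\ge0$ let $c(e,v)$ be the largest $c\in[1-e,c_R]$ such that
\[
jc\,(c-1+e)^2\le v\,(1-jc),
\]
and define
\[
\tau(e,v)=T(c(e,v)),\qquad \tau(1,v)=1 .
\]
The function $\tau$ is continuous and vanishes for $e\le\frac12$. Since $T$ is non-increasing on $[1-e,c_R]$ (see \eqref{eq:Tprime} below), $\tau$ is non-increasing in $v$, and it is never smaller than Razborov's bound.

Finally, a {\em three-block graph} is a graph of the following form, or the complement of one. Take the disjoint union of an anticlique and a clique, and add some vertices that are adjacent to everything. Let the relative sizes of the anticlique, the clique and the added set be $\alpha$, $\alpha'$ and $1-w$. For a given edge density $e$ these graphs form a one-parameter family:
\begin{equation}\label{eq:three}
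\begin{gathered}
\sqrt{1-e}\le w\le1,\qquad \alpha'=\sqrt{w^2-1+e},\qquad \alpha=w-\alpha',\\
p_0=\alpha^3+3\alpha^2\alpha',\qquad p_3=1-3(1-e)(1-w)-w^3+\alpha'^3 .
\end{gathered}
\end{equation}
We call these limiting profiles and their reversals {\em three-block profiles}. We can now state the main theorem.

\begin{thm}\label{thm:main}
A probability vector $p=(p_0,p_1,p_2,p_3)$ belongs to $\Pi_3$ if and only if
\begin{enumerate}[(a)]
\item $v\ge0$;
\item $p_3\ge\tau(e,v)$ and $p_0\ge\tau(1-e,v)$;
\item some three-block profile $q$ of edge density $e$ has $q_0\ge p_0$ and $q_3\ge p_3$.
\end{enumerate}
\end{thm}

Most of the work goes into the necessity of (b), which we state separately.

\begin{thm}\label{thm:tri}
Every $p\in\Pi_3$ satisfies $p_3\ge\tau(e,v)$.
\end{thm}

This improves on Theorem~\ref{thm:raz} whenever $c(e,v)<c_R$, and it is then tight. The extremal graph is the join of $j$ anticliques of relative size $c(e,v)$ with a regular bipartite graph. Graphs of this shape also appear in \cite{gghhkv,lo}.

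As a consequence we obtain the sharp quantitative form of Theorem~\ref{thm:LM}.

\begin{cor}\label{cor:LM}
Let $\frac18\le t\le\rho$ and $v_t(e)=\frac13(2t-1)+e(1-e)$. Let $e_t$ be the least $e\in[0,\frac12]$ with $v_t(e)\ge0$ and $\tau(1-e,v_t(e))\le t$. Then
\[
\min\{p_2:\ p\in\Pi_3,\ p_0\le t,\ p_3\le t\}=3e_t-1-t ,
\]
and the same holds for $p_1$. This minimum is positive for $t<\rho$ and zero for $t=\rho$.
\end{cor}

\begin{rem}
Solving for $e_t$ gives three regimes, whose break points we located numerically. For $t\le0.13886\ldots$ the minimum is $\frac12-t-\sqrt{6t-3/4}$. For $t\ge0.14184\ldots$ it is $12(c^3+c^2-c+\frac16)$, where $c\ge\theta$ and $6c^2(1-2c)=t$. In between it is $2-6c(1-c)-t(1+\frac1c)$, where $0.403<c<0.439$ and $t-\frac{t^2}{3c(1-c)}=c-3c^2(1-c)$.
\end{rem}

Section~\ref{sec:tri} contains the proof of Theorem~\ref{thm:tri}. Theorem~\ref{thm:main} and Corollary~\ref{cor:LM} are proved in Section~\ref{sec:main}, and Section~\ref{sec:final} lists some open questions.

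\section{Proof of Theorem~\ref{thm:tri}}\label{sec:tri}

It is convenient to pass from a graph $G$ to its complement $H$, with a loop added at every vertex, and to allow weights. Thus a {\em weighted graph} is a finite graph $H=(V,E)$ with all loops present and with non-negative vertex weights. Throughout this section, adjacency and degrees refer to $H$.

Integrals are weighted sums over vertices, $|S|$ is the weight of $S$, and $n=|V|$. The neighborhood $N_x$ contains $x$, and $d(x)=|N_x|$. We write $h(S,S')$ for the weight of the ordered adjacent pairs in $S\times S'$, and $h(S)=h(S,S)$. The weight of the ordered pairwise adjacent triples in $S$ is $t(S)$. We abbreviate $h=h(V)$ and $t=t(V)$. Splitting a vertex into adjacent twins changes none of these quantities, so a subset may contain any part of the weight of a vertex. The ordered edges and triangles of $G$ have total weights
\begin{equation}\label{eq:Delta}
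e=n^2-h,\qquad \Delta=n^3-3nh+3\int d^2-t .
\end{equation}

For an integer $j\ge0$ and a real $c>0$ put $b=n-(j+1)c$ and
\begin{align*}
T_j(c)&=3jce-3j(j+1)c^2n+j(j+1)(j+2)c^3,\\
Y_j(c)&=h-(j+1)c^2-b^2 .
\end{align*}
Differentiation gives
\begin{equation}\label{eq:Tprime}
T_j'(c)=-3jY_j(c),\qquad Y_j'(c)=-2(j+1)(c-b).
\end{equation}
So on the interval $\frac n{j+2}\le c\le\frac n{j+1}$, where $0\le b\le c$, the function $Y_j$ decreases and $T_j$ is convex. After rescaling, Theorem~\ref{thm:raz} says that $\Delta\ge T_j(c)$ if $c$ lies in this interval and $Y_j(c)=0$.

We deduce Theorem~\ref{thm:tri} from a stronger statement. Its hypothesis \eqref{eq:hyp} expresses that every set of weight $jc$ has average degree at most $c$.

\begin{prop}\label{prop:key}
Suppose that $0\le b\le c$ and $Y_j(c)\ge0$. If $j\ge1$, suppose also that for some $\lambda\ge0$
\begin{equation}\label{eq:hyp}
\int(d-c+\lambda)_+\le jc\lambda .
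\end{equation}
Then $\Delta\ge T_j(c)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
Give the vertices of a finite graph equal weights with sum $1$, and let $v$ be the variance of $d$. Since $\tau$ is continuous, it suffices to show that $\Delta\ge\tau(e,v)$. Let $c=c(e,v)$. If $c=c_R$ this is Theorem~\ref{thm:raz}.

Otherwise $j\ge1$ and $Y_j(c)\ge0$. With $r=1-jc$ and $I=\int(c-d)=c-1+e\ge0$ we have $jcI^2=vr$, and therefore $\int(c-d)^2=v+I^2=I^2/r$. Take $\lambda=I/(2r)$. If $I=0$ then $d\equiv c$ and \eqref{eq:hyp} holds. If $I>0$ then
\[
\int(d-c+\lambda)_+\le\int\frac{(d-c+2\lambda)^2}{4\lambda}=\frac{I^2/r-4\lambda I+4\lambda^2}{4\lambda}=jc\lambda .
\]
In both cases Proposition~\ref{prop:key} applies.
\end{proof}

We prove Proposition~\ref{prop:key} by induction on $j$, the case $j=0$ being the inequality $\Delta\ge0$. We choose an extremal counterexample, as in \cite{razborov,nikiforov,reiher}. We then delete the neighborhood of a random vertex, as in the proofs of the Gan--Loh--Sudakov conjecture by Chase~\cite{chase} and by Chao and Dong~\cite{CD}. In those proofs all degrees are at most $c$. Here they need not be, and the resulting errors have to be paid for by induced $3$-vertex paths.

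Let $j\ge1$, and scale the weights so that $c=1$. Put
\[
r=1+b=n-j,\qquad u=1-d,\qquad k=(\lambda-u)_+,\qquad k(S)=\int_Sk .
\]
Expanding the definitions gives
\begin{gather}
\Phi:=\Delta-T_j(1)=j+1+b^3-t-3\int u\,(d-b),\label{eq:Phi}\\
Y:=Y_j(1)=b(1-b)-\int u.\notag
\end{gather}
The hypothesis \eqref{eq:hyp} reads $k(V)\le j\lambda$. As $u\ge\lambda-k$, every set $S$ satisfies
\begin{equation}\label{eq:set}
\int_Su\ge\lambda(|S|-j)+k(V\setminus S).
\end{equation}

Suppose that $\Phi<0$. Consider all graphs that are obtained from $H$ by lowering weights and deleting edges other than loops, and that still have $b\ge0$ and $Y\ge0$. They form a compact family, and all of them satisfy \eqref{eq:hyp} with the same $\lambda$. Replace $H$ by a member that minimizes $\Phi$, and discard its vertices of weight zero. Theorem~\ref{thm:raz} shows that $Y>0$. By \eqref{eq:set} with $S=V$ we get $b(1-b)>\lambda(1+b)$. Hence $b>0$ and
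\[
\sigma:=b+\lambda<1 .
\]

For a vertex $x$ let
\[
U_x=V\setminus N_x,\qquad \beta_x=r-d(x)=b+u(x),\qquad Y_x=h(U_x)-j-\beta_x^2 ,
\]
so that $|U_x|=j+\beta_x$. For an ordered pair $x,y$ let
\[
A=N_x\setminus N_y,\quad B=N_y\setminus N_x,\quad M=N_x\cap N_y,\quad O=V\setminus(N_x\cup N_y).
\]
We attach to the pair the symmetric quantities
\[
a=|M|,\qquad z=r-|N_x\cup N_y|=|O|-j,\qquad \kappa=k(N_x\cup N_y),
\]
and write $z(x,y)$ when the pair is not clear from the context. Since $U_x=B\cup O$,
\begin{equation}\label{eq:Yx}
\beta_x=z+|B|,\qquad Y_x=h(B)+2h(B,O)+h(O)-j-(z+|B|)^2 .
\end{equation}
Note that a vertex $y\in U_x$ has degree $d(y)-a=\beta_x-z$ inside $U_x$.

Our choice of $H$ has the following consequences.

\begin{enumerate}[(A)]
\item {\em Every $x$ has $Y_x\ge0$.} The derivatives of $\Delta$ and $T_j(1)$ with respect to the weight of $x$ are $3(|U_x|^2-h(U_x))$ and $6j|U_x|-3j(j+1)$. So the derivative of $\Phi$ is $-3Y_x$. Since $b,Y>0$, we are allowed to lower this weight slightly, and the claim follows from minimality.

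\item {\em Every $x$ has $0\le\beta_x\le1-\lambda$, and hence $k(x)\le\sigma$.} Indeed, \eqref{eq:set} gives $h(U_x)\le\int_{U_x}d\le j+\beta_x-\lambda\beta_x$. Thus $0\le Y_x\le\beta_x(1-\lambda-\beta_x)$.

\item {\em Adjacent pairs have $z\ge0$.} For loops this is (B). Suppose that $x\ne y$ are adjacent, with weights $w_x,w_y$ and with $z<0$. Lower the value of the edge $xy$ from $1$ to $1-s$. This adds $6sw_xw_y(j+z)$ to $\Delta$ and $6sw_xw_yj$ to $T_j(1)$, so $\Phi$ decreases. By Theorem~\ref{thm:raz}, $Y$ cannot vanish for any $s\in[0,1]$. At $s=1$ we contradict minimality.

\item {\em Every pair has $\kappa\le z(a-\sigma)$.} Average \eqref{eq:Yx} with the same identity for $Y_y$, and use $h(A)\le|A|^2$, $h(B)\le|B|^2$ and $z+|A|+|B|=r-a$. This gives
\[
0\le\frac{Y_x+Y_y}2\le\int_Od-j-z(r-a)=z(a-b)-\int_Ou .
\]
By \eqref{eq:set} the last integral is at least $\lambda z+\kappa$.
\end{enumerate}

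The contradiction comes from four lemmas. They involve the quantities
\begin{gather*}
\Xi_x=j+\beta_x^3-t(U_x)+3\int_{U_x}u(y)z(x,y)\,dy,\\
L(x,y)=2z\,k(M)+\min(a,\sigma)\,k(A\cup B),\qquad
\Gamma(x,y)=\begin{cases}a|z|,&z\le0,\\ \min(az,\frac14z^2+\kappa),&z>0.\end{cases}
\end{gather*}
The symbol $\iint'$ denotes integration over ordered non-adjacent pairs $(x,y)$.

\begin{lem}\label{lem:avg}
$n\Phi\ge\int\Xi_x\,dx+3\int u(x)Y_x\,dx$.
\end{lem}

\begin{lem}\label{lem:link}
For every $x$,
\[
\frac{1+\lambda}3\,\Xi_x\ge Y_x\big(k(N_x)-\lambda\big)+\int_{U_x}\big(\Gamma-k(y)az_+\big)\,dy .
\]
\end{lem}

\begin{lem}\label{lem:dir}
$\int k(x)\int_{N_x}(Y_x-Y_y)\,dy\,dx\le\iint'\big(L-k(y)az_+\big)$.
\end{lem}

\begin{lem}\label{lem:pair}
Every pair has $L\le\Gamma$.
\end{lem}

Let us see how they finish the proof. We have $(1+\lambda)u-\lambda\ge-dk$ at every vertex. Indeed, the difference of the two sides is $u^2$ if $u\le\lambda$, and is at least $\lambda^2$ otherwise. Using (A) and the four lemmas in order,
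\begin{align*}
\frac{1+\lambda}3\,n\Phi
&\ge\int Y_x\big(k(N_x)-d(x)k(x)\big)\,dx+\iint{}'\big(\Gamma-k(y)az_+\big)\\
&=\int k(x)\int_{N_x}(Y_y-Y_x)\,dy\,dx+\iint{}'\big(\Gamma-k(y)az_+\big)\\
&\ge\iint{}'(\Gamma-L)\ \ge\ 0 .
\end{align*}
This contradicts $\Phi<0$, and proves Proposition~\ref{prop:key}.\qed
\medskip

It remains to prove the lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:avg}]
We count pairs consisting of a triangle and a vertex adjacent to at least one of its corners. By inclusion--exclusion,
\[
nt-\int t(U_x)\,dx=\int\Big(3d(x)h(N_x)-3\int_{N_x}|N_x\cap N_y|^2\,dy+t(N_x)\Big)dx .
\]
By \eqref{eq:Delta} applied to $N_x$, the integrand on the right is $d(x)^3$ minus the weight of the pairwise non-adjacent triples in $N_x$. Hence $\int t(U_x)\,dx\ge nt-\int d^3$, which is the counting step of \cite{chase,CD}.

Next, $\beta_x+d(x)=r$ implies that $\beta_x^3+d^3=1+b^3-3r\,u(d-b)$ at every $x$. Also, for every $y$,
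\[
\int_{U_y}z(x,y)\,dx=\beta_y(j+\beta_y)-h(U_y)=-j\big(d(y)-b\big)-Y_y .
\]
Substituting these three facts in the definition of $\Xi_x$, we obtain
\[
\int\Xi_x\,dx\le n(j+1+b^3-t)-3(r+j)\int u(d-b)-3\int u(x)Y_x\,dx .
\]
Since $r+j=n$, the lemma follows from \eqref{eq:Phi}.
\end{proof}

For Lemma~\ref{lem:link} we need the induction hypothesis in a linear form.

\begin{lem}\label{lem:lin}
Let $U$ be a weighted graph with degree function $d_U$ and $|U|=j+\beta$, where $0\le\beta\le1$. Suppose that $h(U)\le|U|$ and that $Y_U:=h(U)-j-\beta^2\ge0$. Put $K=\int_U(d_U-1+\lambda)_+$. Then
\[
\Phi_U:=j+\beta^3-t(U)-3\int_U(1-d_U)(d_U-\beta)\ \ge\ 3Y_U\,\frac{(j-1)\lambda-K}{1+\lambda}.
\]
\end{lem}

\begin{proof}
Let $i=j-1$, and let $\Delta$, $T_i$, $Y_i$ refer to $U$. Then $\Phi_U=\Delta-T_i(1)$ and $Y_U=Y_i(1)$. If $i=0$ the left side is non-negative and the right side is not positive.

Let $i\ge1$, and define $c\ge1-\lambda$ by $ic(c-1+\lambda)=K$. Then
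\[
K-i\lambda=i(c-1)(c+\lambda)\ge i(c-1)(1+\lambda).
\]
So it suffices to show that $\Delta\ge T_i(1)-3iY_U(c-1)$. The right side is the tangent to $T_i$ at $1$, and $T_i$ is convex on the interval $J=[\frac{|U|}{i+2},\frac{|U|}{i+1}]$, which contains $1$.

Since $h(U)\le|U|\le|U|^2/(i+1)$, there is $c_0\ge1$ in $J$ with $Y_i(c_0)=0$. If $c\ge c_0$, then Theorem~\ref{thm:raz} gives
\[
\Delta\ge T_i(c_0)\ge T_i(1)-3iY_U(c_0-1)\ge T_i(1)-3iY_U(c-1).
\]
If $c<c_0$, then $ic\le|U|$, and so
\[
\frac{|U|^2}{i+2}\le j+\beta^2\le h(U)\le|U|(1-\lambda)+K\le|U|c .
\]
Thus $c\in J$ and $Y_i(c)\ge0$. The induction hypothesis applies, with $c-1+\lambda$ in place of $\lambda$, and gives $\Delta\ge T_i(c)$. Convexity completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:link}]
Fix $x$. For $y\in U_x$, the symbols $a,z,\kappa$ refer to the pair $(x,y)$. The vertices with $z>0$ are those of low degree in $U_x$, and we remove some of them before applying Lemma~\ref{lem:lin}.

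Let $C=\{y\in U_x:z>0\}$. Choose $D\subseteq C$, splitting vertices if necessary, that maximizes $\int_D(4z-g)$, where $g(y)=|D\setminus N_y|$. The derivative with respect to the weight of $y$ in $D$ is $4z-2g(y)$. Hence
\begin{equation}\label{eq:D}
g\le2z\ \text{ on }D,\qquad g\ge2z\ \text{ on }C\setminus D .
\end{equation}
For $y\in D$ put $\bar z=z-g/2$, so that $0\le\bar z\le z$.

For $0\le s\le1$ let $U^s$ be $U_x$ with the weights in $D$ multiplied by $1-s$. Let $d_s$ be its degree function, and put
\[
\beta_s=|U^s|-j,\qquad z_s=\beta_s-d_s=z-sg,\qquad Y^s=h(U^s)-j-\beta_s^2 .
\]
Then $\frac d{ds}Y^s=2\int_Dz_s$. So \eqref{eq:D} gives $Y^s\ge Y_x\ge0$, and $Y^1=Y_x+2\int_D\bar z$. Exactly as in (B) we have $h(U^s)\le|U^s|-\lambda\beta_s$, and therefore $0\le\beta_s\le1-\lambda$. Define
\[
\Xi^s=j+\beta_s^3-t(U^s)+3\int_{U^s}u\,z_s ,
\]
where $u$ is still the function $1-d$ of the whole graph. Thus $\Xi^0=\Xi_x$.

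We first estimate $\Xi^1$. In the notation of Lemma~\ref{lem:lin},
\[
\Xi^1=\Phi_{U^1}+3\int_{U^1}(d-d_1)(-z_1).
\]
On $U^1=U_x\setminus D$ we have $d-d_1\ge a$, and $-z_1\ge|z|$ by \eqref{eq:D}. The quantity $K$ of Lemma~\ref{lem:lin} is at most $k(U_x)\le j\lambda-k(N_x)$. Hence
\begin{equation}\label{eq:end}
\frac{\Xi^1}3\ge\frac{Y_x(k(N_x)-\lambda)}{1+\lambda}-\frac{2\lambda}{1+\lambda}\int_D\bar z+\int_{U_x\setminus D}a|z| .
\end{equation}

We next estimate $\Xi^0-\Xi^1$. Differentiating,
\[
-\frac13\frac{d\,\Xi^s}{ds}=\int_D\Big(\beta_s^2-h(U^s\cap N_y)+u(y)z_s(y)+\int_{U^s\setminus N_y}u\Big)dy .
\]
Here $h(U^s\cap N_y)\le d_s(y)^2$. The set $U^s\setminus N_y$ has weight $j+z_s(y)$ and is disjoint from $N_x\cup N_y$. So by \eqref{eq:set} the inner integral is at least $\lambda z_s(y)+\kappa$. Fix $y\in D$ and put $\nu=|D\cap N_y|\le d_0$. Then $d_s=d_0-s\nu$ and $\beta_s=d_0+z-s(\nu+g)$, and
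\[
\int_0^1(\beta_s^2-d_s^2)\,ds=d_0\bar z+\Big(d_0\bar z-\nu\big(z-\tfrac23g\big)\Big)+\Big(z^2-zg+\tfrac13g^2\Big)\ge d_0\bar z+\tfrac14z^2 .
\]
The inequality holds because $d_0\bar z\ge\nu\bar z\ge\nu(z-\frac23g)$, and because the last bracket equals $\frac14z^2+\frac13(g-\frac32z)^2$. As $d_0+u=1-a$, we get
\begin{equation}\label{eq:path}
\frac{\Xi^0-\Xi^1}3\ge\int_D\Big(\tfrac14z^2+\kappa+(1-a+\lambda)\bar z\Big).
\end{equation}

Add \eqref{eq:end} and \eqref{eq:path}, and multiply by $1+\lambda$. A vertex of $U_x\setminus D$ contributes at least $a|z|\ge\Gamma$. A vertex $y\in D$ contributes at least $\Gamma+\big(1+\lambda^2-(1+\lambda)a\big)\bar z$. Since $a\le d(y)\le1-\lambda+k(y)$ and $k(y)\le1$,
\[
a\big(1+\lambda-k(y)\big)\le1-(\lambda-k(y))^2\le1 .
\]
So the coefficient of $\bar z$ is at least $-k(y)a$, and $y$ contributes at least $\Gamma-k(y)az$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dir}]
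Let $x,y$ be adjacent. By \eqref{eq:Yx} and its counterpart for $y$,
\begin{align*}
Y_x-Y_y={}&\int_A\big(|A\setminus N_w|-2|O\cap N_w|+2z\big)\,dw\\
&-\int_B\big(|B\setminus N_w|+2z\big)\,dw+2h(B,O).
\end{align*}
For $w\in A$ we have $z(y,w)=z+|A\setminus N_w|-|O\cap N_w|$, so the first integrand is at most $2z(y,w)$. Similarly $z(x,w)\le z+|B\setminus N_w|$ for $w\in B$. As $z\ge0$ by (C), the second integrand is at least $z(x,w)_+$. Hence
\[
Y_x-Y_y\le2\int_Az(y,w)\,dw-\int_Bz(x,w)_+\,dw+2h(B,O).
\]
Multiply by $k(x)$, integrate over adjacent pairs, and group each term according to the non-adjacent pair that it involves. The first term gives $\iint'2z\,k(M)$. The second gives $-\iint'k(x)az_+$, which equals $-\iint'k(y)az_+$ by symmetry. The third gives
\[
2\iint_{w\notin N_y}\ \int_{N_y\setminus N_w}k(x)\,\big|(N_y\cap N_w)\setminus N_x\big|\,dx\,dy\,dw .
\]
The last factor is at most $|N_y\cap N_w|$. If $k(x)>0$, it is also at most
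\[
|N_y\setminus N_x|=\beta_x-z(x,y)\le\beta_x\le\sigma ,
\]
by (C) again. Symmetrizing in $y$ and $w$, we bound the third term by $\iint'\min(a,\sigma)\,k(A\cup B)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
Recall that $k(M)+k(A\cup B)=\kappa$. If $z\le0$, then (D) gives $\kappa\le|z|(\sigma-a)\le|z|$, and so $L\le a\kappa\le a|z|$.

Let $z>0$ and put $q=a-\sigma$. By (D) we have $q\ge0$ and $\kappa\le zq$. Moreover $z+a\le r$, so $z+q\le1$.

We first show that $L\le\kappa+\frac14z^2$. We have $L\le\max(2z,1)\kappa$, which settles the case $z\le\frac12$. For $z>\frac12$,
\[
(2z-1)\kappa\le(2z-1)z(1-z)\le\tfrac14z^2 ,
\]
because $8z^2-11z+4>0$ for all $z$.

We next show that $L\le az$. We have $L/z\le2k(M)+\sigma q$. If $\sigma\le\frac14$, then $k(M)\le a\sigma$ by (B), and $L/z\le3a\sigma\le a$. If $\sigma\ge\frac14$, we use $k(M)\le zq\le q(1-q)$ and get
\[
a-L/z\ge\sigma(1-q)-q(1-2q)\ge\tfrac14(8q^2-5q+1)>0 .\qedhere
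\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We return to the graph $G$ and to the notation of the introduction. Condition (a) is necessary because $v$ is a variance. Condition (b) is Theorem~\ref{thm:tri}, applied to a sequence of graphs and to their complements. The theorem therefore follows from the two propositions below.

\begin{prop}\label{prop:upper}
Every $p\in\Pi_3$ satisfies (c).
\end{prop}

\begin{prop}\label{prop:fill}
Every probability vector that satisfies (a), (b) and (c) belongs to $\Pi_3$.
\end{prop}

The reduction to threshold graphs in the next proof is well known; see \cite{csikvari,hlnps2}. Reductions to a few blocks, for other objective functions, appear in \cite{hlnps2,BP,BGLMMV}.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $G$ have $n$ vertices. Given two vertices $x,y$, let $A$ be the set of other vertices that are adjacent to $x$ but not to $y$, and define $B$ symmetrically. Suppose that neither set is empty, and move the edges between $y$ and $B$ over to $x$. This preserves the number of edges. It adds one $3$-clique for each edge between $A$ and $B$, and one $3$-anticlique for each non-edge between them. So the process terminates, in a threshold graph. Its vertices can be ordered so that each is adjacent either to all later vertices or to none of them.

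Define $F:[0,1]\to\mathbb R$ by $F(0)=0$, with slope $+1$ or $-1$ on $[\frac{i-1}n,\frac in]$ according as the $i$-th vertex is of the first or the second kind. A triple is a clique exactly when its first two vertices are of the first kind, and similarly for anticliques. Hence, up to $O(1/n)$, we have $p_3=\frac34\int(y+F)^2dy$ and $p_0=\frac34\int(y-F)^2dy$, and
\[
e=\frac12+\int F,\qquad p_3-p_0=3\int yF,\qquad p_3+p_0=\frac12+\frac32\int F^2 .
\]
Consider the continuous functions that vanish at $0$, consist of at most $n$ linear pieces of slopes $\pm1$, and have the same $\int F$ and $\int yF$. Replace $F$ by one of them that maximizes $\int F^2$. This preserves $e$ and decreases neither $p_0$ nor $p_3$. A function with at most three pieces corresponds to a three-block profile, and these profiles form a compact set. It therefore suffices to show that $F$ has at most two turning points.

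Otherwise, let $y_1<y_2<y_3$ be the last three turning points, and put $y_4=1$. Replacing $F$ by $-F$ if necessary, assume that $y_1$ is a local maximum. We vary $y_1,y_2,y_3$. The gradients of the two constraints have coordinates $\pm2(1-y_i)$ and $\pm(1-y_i^2)$, so they are independent. By the method of Lagrange multipliers there is an affine function $\ell$ such that $f=F-\ell$ has $\int_{y_i}^1f=0$ for $i=1,2,3$. Thus $f$ is affine with mean zero on each $[y_i,y_{i+1}]$, and
\[
f(y_1)=-f(y_2)=f(y_3)=-f(y_4)=:\eta .
\]
Let $l_i=y_{i+1}-y_i$. The slopes of $f$ on the first two intervals are $-2\eta/l_1$ and $2\eta/l_2$, and they differ by $2$. Hence $\eta=l_1l_2/(l_1+l_2)$. The first and third slopes are equal, so $l_3=l_1$.

Move the turning points so that $F$ increases by $\epsilon C_i$ in the interior of the $i$-th interval, and put $C_0=0$. The $i$-th turning point then moves by $\pm\epsilon(C_i-C_{i-1})/2$. The change in $\int f^2$ is $\epsilon^2Q+O(\epsilon^3)$, where
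\[
Q=\sum_{i=1}^3l_iC_i^2-\frac\eta2\sum_{i=1}^3(C_i-C_{i-1})^2 .
\]
The second sum accounts for the short ramps at the turning points. The midpoints of the three intervals are equally spaced, so the direction $C=(1/l_1,-2/l_2,1/l_1)$ is tangent to both constraints. For this direction,
\[
Q=\frac{l_2^2+4l_1l_2}{2l_1l_2(l_1+l_2)}>0 .
\]
This violates the second-order necessary condition for a constrained maximum.
\end{proof}

The next proof fills in the region by a topological argument, as was done for the $(p_0,p_3)$ plane in~\cite{hlnps}.

\begin{proof}[Proof of Proposition~\ref{prop:fill}]
Let $p$ satisfy (a), (b) and (c), and let $q$ be as in (c). We may assume that $0<e<1$, since otherwise $p=q$. The profile of every graphon lies in $\Pi_3$, so we look for a graphon with profile $p$. We write $v(W)$ and $p_i(W)$ for the parameters of a graphon $W$. We will construct an $L^1$-continuous path of graphons of edge density $e$, from a regular graphon to the three-block graphon with profile $q$, such that along the path
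\begin{equation}\label{eq:star}
v(W)=v\quad\Longrightarrow\quad p_3(W)\le p_3 .
\end{equation}
The blocks of a step function can be permuted continuously in $L^1$ without changing its profile, so we ignore their order when joining paths.

Let $j$, $c_R$ and $T$ be as in the introduction. For $c\in[1-e,c_R]$ put $r=1-jc$ and $b=r-c$. Let $W(c,\alpha)$ be the join of $j$ anticliques of measure $c$ with a bipartite graphon whose sides have measures $\alpha$ and $r-\alpha$. The density between these two sides is constant, and is chosen so that the total edge density is $e$. The bipartite graphon must then contribute
\[
\mu=r^2+jc^2-(1-e)=2bc-Y_j(c)
\]
to the edge density. The first expression is at least $c-(1-e)\ge0$, and the second is at most $2bc$. So $W(c,\alpha)$ exists for all $\alpha\in[r/2,c]$. Direct counting shows that its triangle density is $T(c)$. The path has four stages.

\begin{itemize}
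\item Take $W=W(c,r/2)$, with $c$ increasing from $1-e$ to $c_R$. Here $v(W)=jc(c-1+e)^2/r$. So we start at a regular graphon, and $p_3(W)=\tau(e,v(W))$ throughout. Thus \eqref{eq:star} follows from (b).

\item Take $W=W(c_R,\alpha)$, with $\alpha$ increasing from $r/2$ to $c_R$. Here $p_3(W)=T(c_R)\le\tau(e,v)\le p_3$. We end at the complete multipartite graphon with $j+1$ parts of measure $c_R$ and one of measure $b$.

\item Let the measure $\alpha$ of the first part increase from $c_R$ to $\sqrt{1-e}$. Cut the rest into as many parts of measure $y$ as possible and one smaller part, and take the complete multipartite graphon. As $y$ runs over $(0,1-\alpha]$, the sum of the squared measures of these other parts increases continuously through $(0,(1-\alpha)^2]$. For $\alpha\ge c_R$ we have $1-e-\alpha^2\le(1-\alpha)^2$. So a unique $y$, depending continuously on $\alpha$, gives edge density $e$. In the limit $y\to0$, and we reach the join of an anticlique and a clique. At this stage $p_1(W)=0\le p_1$, so \eqref{eq:star} follows from \eqref{eq:coords}.

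\item We are now at the end $w=\sqrt{1-e}$ of the family \eqref{eq:three}. Along that family $dp_3/dw=3\alpha\alpha'\ge0$. Also $p_0=\frac12(3(1-e)\alpha-\alpha^3)$ is non-increasing in $w$, because $\alpha\le\sqrt{1-e}$ decreases with $w$. By complementation, the other family of three-block graphons of edge density $e$ connects the same two endpoints and has the same monotonicity. We follow the appropriate family until we reach $q$. At this stage $p_0(W)\ge q_0\ge p_0$, so \eqref{eq:star} follows from the first identity in \eqref{eq:coords}.
\end{itemize}

Call this path $W_0(s)$, $0\le s\le1$. Apply the same construction to the reversal of $p$, and take complements. This gives a second path $W_1(s)$, from a regular graphon to the same endpoint. Along it, $v(W)=v$ implies $p_0(W)\le p_0$, and hence $p_3(W)\ge p_3$.

For $(s,s')\in[0,1]^2$ let $W=(1-s')W_0(s)+s'W_1(s)$. All these graphons have edge density $e$. On the side $s=0$ we have $v(W)=0\le v$. On the side $s=1$ we have $v(W)\ge v$, since $q_0+q_3\ge p_0+p_3$. By the standard crossing property of the square, the closed set $\{v(W)=v\}$ has a connected subset that meets both sides $s'=0$ and $s'=1$. The function $p_3(W)$ is at most $p_3$ on the first of these sides and at least $p_3$ on the second. So it equals $p_3$ somewhere in this subset, and there the profile of $W$ is $p$.
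\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LM}]
The value $e=\frac12$ satisfies both conditions, so $e_t$ exists. Let $p\in\Pi_3$ have $p_0,p_3\le t$. Adding isolated vertices does not increase $p_2$ or $p_3$, and moves $p_0$ continuously towards $1$. So we may assume that $p_0=t$. By \eqref{eq:coords} we have $0\le v\le v_t(e)$, and therefore $\tau(1-e,v_t(e))\le\tau(1-e,v)\le t$. Hence $e\ge e_t$, and $p_2=3e-1+t-2p_3\ge3e_t-1-t$.

Conversely, let $e=e_t$ and $p=(t,\,2-3e-t,\,3e-1-t,\,t)$. Its parameters are $e$ and $v_t(e)$, and $p_1\ge0$. By the definition of $e_t$, Razborov's bound at edge density $1-e$ is at most $t\le\rho<\frac29$. Thus $e=2c^2+(1-2c)^2$ for some $c\in(\frac13,\frac12]$ with $6c^2(1-2c)\le\rho$. This means that $c\ge\theta$. Consequently
\[
p_2\ge3\big(2\theta^2+(1-2\theta)^2\big)-1-t=\rho-t\ge0 .
\]
Conditions (a) and (b) hold by the choice of $e_t$, and because $\tau(e,\cdot)=0$. For (c), take a clique together with isolated vertices. As $\frac13<e\le\frac12$, it has $q_3=e^{3/2}>0.19$ and $q_0=1-3e+2e^{3/2}>0.2$. So $p\in\Pi_3$.

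We have also seen that the minimum is at least $\rho-t$. At $t=\rho$ it is zero, as is shown by three disjoint cliques of relative sizes $\theta,\theta,1-2\theta$. The claim for $p_1$ follows by complementation.
\end{proof}

\section{Further directions and discussion}\label{sec:final}

Schein~\cite{schein} recently proved that interior points of $\Pi_3$ are realized exactly by graphs of every large order, subject only to the obvious arithmetic conditions. Theorem~\ref{thm:main} identifies the points to which his result applies. Several questions remain open.

\begin{enumerate}
\item What is the largest $\rho_4$ such that $p_0,p_3<\rho_4$ forces $4$-universality? Hefetz and Tyomkyn~\cite{HT} proved that $\rho_4>\frac18$. The graphon $W(c,r/2)$ with $j=1$ and $c=1-e=0.40387\ldots$ is tripartite and has $p_0=p_3=0.13886\ldots$. Hence $\rho_4<0.139$.

\item Which graphons attain equality in Theorem~\ref{thm:tri}? In our construction the regular bipartite graph can be replaced by any regular triangle-free graph of the same density. We expect that there are no other examples when $c(e,v)<c_R$. For Theorem~\ref{thm:raz} the corresponding question was answered by Pikhurko and Razborov~\cite{PR}.

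\item Do the same graphs minimize the density of $K_r$, for $r\ge4$, given $e$ and $v$ with $c(e,v)<c_R$? This would refine the theorems of Nikiforov~\cite{nikiforov} and Reiher~\cite{reiher}.
\end{enumerate}

\end{document}
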